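\documentclass[10pt,reqno]{amsart}

\usepackage{a4wide}
\usepackage{amssymb}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage[hidelinks]{hyperref}

\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{corollary}[proposition]{Corollary}
\newtheorem{lemma}[proposition]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
\newtheorem{questions}[proposition]{Questions}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\GG}{\mathbb{G}}
\newcommand{\KK}{\mathbb{K}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\rM}{\mathrm{M}}
\newcommand{\rN}{\mathrm{N}}
\newcommand{\dd}{\mathrm{d}}
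\newcommand{\ee}{\mathrm{e}}
\newcommand{\eps}{\varepsilon}
\newcommand{\vtens}{\mathbin{\overline{\otimes}}}
\newcommand{\Linf}{\mathsf{L}^{\!\infty}}
\newcommand{\rprod}{\sideset{}{'}\prod}
\DeclareMathOperator{\B}{B}

\numberwithin{equation}{section}

\title[Groups with a prescribed injective von Neumann algebra]{Locally compact groups with a prescribed injective von~Neumann algebra}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine which injective factors with separable predual are group von Neumann algebras. Apart from the matrix algebras $M_n(\mathbb{C})$ with $n>1$, each of them is isomorphic to $L(G)$ for a second countable, totally disconnected, metabelian locally compact group $G$. This includes all injective factors of type $\mathrm{III}_0$, so every ergodic flow is the flow of weights of a group factor. The groups are built from infinite products of local fields, restricted with respect to a compact open subgroup which is not a product.

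The method also applies to algebras with a center. We show that a properly infinite von Neumann algebra with separable predual and without minimal projections is injective if and only if it is the von Neumann algebra of a solvable locally compact group.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

The von Neumann algebra $L(G)$ generated by the left regular representation of a group has been a basic supply of factors since the work of Murray and von Neumann (\cite{MvN}). When $G$ is amenable, $L(G)$ is injective, and injective factors with separable predual have been classified (\cite{Connes,Krieger,Haagerup}). This raises the converse problem: which entries of the classification come from locally compact groups? We will prove that all of them do, except for the matrix algebras $M_n(\CC)$ with $n>1$, and that the group can always be chosen totally disconnected and metabelian. More generally, we realize by a solvable group every properly infinite injective von Neumann algebra with separable predual which has no minimal projections.

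For discrete $G$ the algebra $L(G)$ is finite, and for unimodular or connected $G$ it is semifinite (for the latter see \cite{Dixmier}). Group factors of type $\mathrm{III}$ were studied in the 1970s by Blackadar (\cite{Blackadar}) and Sutherland (\cite{Sutherland}), and all the types $\mathrm{III}_\lambda$, $\lambda\in[0,1]$, are known to occur. For $\lambda>0$ there is only one injective factor of type $\mathrm{III}_\lambda$. The difficulty lies in type $\mathrm{III}_0$, where there is one injective factor for each properly ergodic flow. Many such factors have been obtained from restricted direct products of $p$-adic affine groups (\cite{Blackadar}, see also \cite{BocaZaharescu}). Their quantum counterparts appear in the work of Fima on locally compact quantum groups (\cite{Fima}) and of Krajczok and So{\l}tan on compact ones (\cite{KS}). All these product constructions lead to infinite tensor products of semifinite factors. The flows of weights of such factors are approximately transitive, which is a severe restriction (\cite{CW1,CW2}). We know of no earlier construction, for groups or for quantum groups, which reaches an arbitrary flow.

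We start from the scheme used in \cite{KS}. There, a type $\mathrm{I}$ algebra is turned into a factor of type $\mathrm{II}_\infty$ by a countable dense subgroup of a continuous group of symmetries (a step taken from \cite{KW}), and type $\mathrm{III}$ is reached by an infinite product of such blocks. The central observation of that paper is that the centralizer of the Haar state becomes a factor once every block is repeated infinitely many times. Our blocks are fields of Laurent series, on which rational functions act by multiplication. Infinite repetition gives us a factor of type $\mathrm{II}_\infty$ whose trace is scaled by group automorphisms, and we use it to prescribe the modular function of our groups. The new step is to form a second infinite product with respect to a compact open subgroup which couples the blocks to a compact group $X$. The coupling has to be additive. Nevertheless the valuation in each block then records the value of a character of $X$, and real linear combinations of characters approximate arbitrary functions on $X$. In this way arbitrary real cocycles of a hyperfinite equivalence relation enter the modular theory of $L(G)$.

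Section \ref{sectFlow} collects the facts about the flow of weights which we take from the literature. In Section \ref{sectProducts} we introduce the blocks and prove the result on infinite repetition, Theorem \ref{thmRep}. Section \ref{sectTwisted} contains the main construction, which attaches a group to what we call a linear cocycle, and the computation of its flow of weights. In Section \ref{sectCocycles} we show that linear cocycles produce all flows. The classification of injective group factors, Theorem \ref{thmFactors}, follows in Section \ref{sectFactors}. Lastly, Section \ref{sectTypeI} explains how to add a direct summand of type $\mathrm{I}$, which leads to Theorem \ref{thmDiffuse}. Algebras which have both a non-trivial center and a minimal projection are not covered by our results.

\subsection{Notation and conventions}\hspace*{\fill}

All von Neumann algebras are non-zero and have separable predual, all locally compact groups are second countable and all measure spaces are standard and $\sigma$-finite. Null sets are disregarded, so ``free'' means essentially free. A locally compact group always carries its Haar measure. For $b\in\FF_2$ we denote by $[b]$ the corresponding real number $0$ or $1$.

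If a countable group $Q$ acts by continuous automorphisms on a locally compact abelian group $E$, we let $\delta_E\colon Q\to\RR$ be the homomorphism such that $g\in Q$ multiplies the measure of every set by $\ee^{\delta_E(g)}$. The group $Q$ also acts on the Pontryagin dual $\widehat{E}$, with $\delta_{\widehat{E}}=-\delta_E$, and the Fourier transform gives
\begin{equation}\label{LG}
L\bigl(\widehat{E}\rtimes Q\bigr)\cong\Linf(E)\rtimes Q.
\end{equation}
If $E$ has finite exponent then so does $\widehat{E}$, and $\widehat{E}\rtimes Q$ is totally disconnected.

\section{Injective algebras and the flow of weights}\label{sectFlow}

By a \emph{flow} we mean a non-singular action $F$ of $\RR$ on a probability space $(Y,\nu)$, considered up to conjugacy of the induced action on $\Linf(Y)$. We do not assume ergodicity. The \emph{flow of weights} of a von Neumann algebra $\rM$ is the restriction of the dual action to the center of the crossed product of $\rM$ by a modular group (\cite{CT}, \cite[Chapter XII]{Takesaki}). Its fixed point algebra is the center of $\rM$.

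\begin{theorem}[Connes, Krieger, Haagerup]\label{thmClass}
Let $\rM$ and $\rN$ be properly infinite injective von Neumann algebras without direct summands of type $\mathrm{I}$. If their flows of weights are conjugate then $\rM\cong\rN$.
\end{theorem}

For factors this is contained in \cite{Connes,Krieger,Haagerup}. The general case follows by reduction theory. Indeed, the central decomposition of $\rM$ consists of injective factors of types $\mathrm{II}_\infty$ and $\mathrm{III}$, and their flows of weights form the ergodic decomposition of the flow of weights of $\rM$ (\cite{SutherlandDI,HS}). A conjugacy therefore identifies the centers of $\rM$ and $\rN$ in such a way that almost all corresponding fibers are isomorphic. This implies that the direct integrals are isomorphic (\cite[Section IV.8]{Takesaki}).

Let a countable group $Q$ act non-singularly on $(\Omega,\mu)$ and let $c\colon Q\times\Omega\to\RR$ be a cocycle. The \emph{skew product} is the action
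\[
g(\omega,s)=\bigl(g\omega,s+c(g,\omega)\bigr),\qquad g\in Q,\ (\omega,s)\in\Omega\times\RR.
\]
Translations of the variable $s$ define a flow on $\Linf(\Omega\times\RR)^Q$, called the \emph{Mackey range} of $c$. The same definition applies to cocycles on countable equivalence relations. The Mackey range is not affected by adding a coboundary to $c$, nor by restricting the relation to a set which meets almost every class.

If the action is free, the flow of weights of $\Linf(\Omega)\rtimes Q$ is the Mackey range of $-\log\frac{\dd(\mu\circ g)}{\dd\mu}$ (\cite{CT}, \cite[Chapter XIII]{Takesaki}). The skew product for this cocycle is the \emph{Maharam extension}, and it preserves the measure $\dd\mu\,\ee^s\dd s$. In particular, for a free action the flow of weights of \eqref{LG} is the Mackey range of the homomorphism $-\delta_E$.

The remaining hypotheses of Theorem \ref{thmClass} will be checked by means of the next lemma.

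\begin{lemma}\label{lemType}
Let a countable group $Q$ act non-singularly on $\Omega_1\times\Omega_2$. Suppose that a subgroup $Q_1$ acts only on the second coordinate, by a free ergodic action preserving an infinite non-atomic measure. Then $\rM=\Linf(\Omega_1\times\Omega_2)\rtimes Q$ is properly infinite and has no direct summand of type $\mathrm{I}$.
\end{lemma}

\begin{proof}
The unital subalgebra $\rN=\Linf(\Omega_2)\rtimes Q_1$ is a factor of type $\mathrm{II}_\infty$, so $\rM$ is properly infinite. Composing the canonical expectation onto $\Linf(\Omega_1)\vtens\rN$ with a slice map we obtain a faithful normal conditional expectation $\EE\colon\rM\to\rN$. If $z\in\rM$ is a non-zero central projection then $\EE(z)$ is a positive scalar, and $x\mapsto\EE(z)^{-1}z\EE(x)$ is a normal conditional expectation of $z\rM$ onto $z\rN\cong\rN$. The range of a normal conditional expectation on a type $\mathrm{I}$ algebra is of type $\mathrm{I}$ (\cite{Tomiyama}), so $z\rM$ is not of type $\mathrm{I}$.
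\end{proof}

\section{Infinite products of local fields}\label{sectProducts}

For a prime power $q$ let $\KK_q=\FF_q((\varpi))$ be the field of Laurent series. We write $v$ for its valuation, normalized by $v(\varpi)=1$, and $\cO_q=\FF_q[[\varpi]]$ for its ring of integers. The units $\cO_q^\times$ occupy the proportion $1-\frac1q$ of $\cO_q$. Let
\[
\Theta_q=\FF_q(\varpi)^\times
\]
be the countable group of non-zero rational functions. It acts on $\KK_q$ by multiplication, and $\delta_{\KK_q}(\tau)=-v(\tau)\log q$. The action is free. It is also ergodic, because $\Theta_q$ is dense in $\KK_q^\times$. The crossed products $\Linf(\KK_q)\rtimes\Theta_q$ take the place of the type $\mathrm{II}_\infty$ blocks of \cite{KS}.

Let $(E_i)_{i\in I}$ be a countable family of locally compact abelian groups with compact open subgroups $U_i$, and let $m_i$ be the Haar measure of $E_i$ with $m_i(U_i)=1$. The \emph{restricted product} $E=\prod'_i(E_i,U_i)$ consists of the points of $\prod_iE_i$ whose $i$-th coordinate lies in $U_i$ for all but finitely many $i$. It is topologized so that $\prod_iU_i$ is a compact open subgroup.

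\begin{lemma}\label{lemProd}
\noindent
\begin{enumerate}
\item\label{lemProd1} If $\Phi_i\subset E_i$ are Borel sets with $\sum_im_i(U_i\setminus\Phi_i)<+\infty$, then almost every point of $E$ has its $i$-th coordinate in $\Phi_i$ for all but finitely many $i$.
\item\label{lemProd2} If for each $i$ a countable group $H_i$ acts non-singularly and ergodically on $E_i$, then $\bigoplus_iH_i$ acts ergodically on $E$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose summable numbers $\theta_i\in\left]0,1\right[$ and probability measures $m_i'$ equivalent to $m_i$ whose restrictions to $U_i$ are multiples of $m_i$ of mass at least $1-\theta_i$. The product of the $m_i'$ is concentrated on $E$. It is equivalent to the Haar measure on each set $\prod_{i\in I_0}E_i\times\prod_{i\notin I_0}U_i$ with $I_0$ finite, and hence on $E$. Statement \eqref{lemProd1} is now the Borel--Cantelli lemma. In \eqref{lemProd2} an invariant function does not depend on any finite set of coordinates, so it is constant by Kolmogorov's zero-one law.
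\end{proof}

We fix for the rest of the paper the groups
\[
W=\rprod_{n\in\NN}\bigl(\KK_2\times\KK_3,\cO_2\times\cO_3\bigr),\qquad
W_0=\prod_{n\in\NN}(\cO_2\times\cO_3),\qquad
P=\bigoplus_{n\in\NN}(\Theta_2\times\Theta_3).
\]
The group $P$ acts freely on $W$, and the image of $\delta_W$ is the dense subgroup
\[
\Gamma=\ZZ\log2+\ZZ\log3\subset\RR.
\]
Put $P^0=\ker\delta_W$. The algebra $\Linf(W)\rtimes P^0$ is the centralizer of the Plancherel weight of $\widehat{W}\rtimes P$, so the following is the counterpart of \cite[Theorem 3.1]{KS}. As in that result, a change in one coordinate is compensated by the opposite change in another copy of the same block.

\begin{theorem}\label{thmRep}
The action of $P^0$ on $W$ is ergodic.
\end{theorem}

\begin{proof}
Let $\phi\in\Linf(W)$ be $P^0$-invariant. The elements of $P$ all of whose entries have valuation zero belong to $P^0$. They are dense in the compact group $\prod_n(\cO_2^\times\times\cO_3^\times)$, which acts continuously on $W$. Hence $\phi$ is invariant under this compact group, so $\phi(w)$ depends only on the valuations of the coordinates of $w$.

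Consider two coordinates of $w$ which lie in the same field. Their valuations can be exchanged by multiplying one of them by a suitable $\varpi^k$ and the other by $\varpi^{-k}$, and this is the action of an element of $P^0$. It follows that $\phi$ is invariant under finite permutations of the blocks. By the Hewitt--Savage zero-one law, $\phi$ is constant on $W_0$.

Almost every $w\in W$ has no zero coordinate and has infinitely many coordinates of positive valuation in each of the two fields. Only finitely many coordinates have negative valuation. We may multiply one of these by $\varpi$, and a coordinate of positive valuation in the same field by $\varpi^{-1}$. After finitely many such steps we arrive in $W_0$. Thus $P^0W_0$ is conull and $\phi$ is constant.
\end{proof}

\section{Twisted restricted products}\label{sectTwisted}

\subsection{Linear cocycles}\hspace*{\fill}

\begin{definition}\label{defLinear}
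Let a countable abelian group $\Lambda$ act freely, by continuous automorphisms, on a compact abelian group $X$ of exponent $2$. Suppose that we are given
\begin{itemize}
\item a countable set $J$ on which $\Lambda$ acts with finite orbits,
\item continuous homomorphisms $\ell_j\colon X\to\FF_2$ ($j\in J$) such that for each $\lambda\in\Lambda$ we have $\ell_{\lambda j}\circ\lambda=\ell_j$ for all but finitely many $j$,
\item numbers $a_j\in\Gamma$ ($j\in J$) which are constant on $\Lambda$-orbits.
\end{itemize}
The \emph{linear cocycle} associated with these data is the finite sum
\begin{equation}\label{linear}
c(\lambda,x)=\sum_{j\in J}a_j\Bigl(\bigl[\ell_{\lambda j}(\lambda x)\bigr]-\bigl[\ell_j(x)\bigr]\Bigr),\qquad\lambda\in\Lambda,\ x\in X.
\end{equation}
\end{definition}

Formally, $c$ is the coboundary of the possibly divergent series $\sum_ja_j[\ell_j(x)]$. A reader interested only in factors may assume throughout that $\Lambda$ acts trivially on $J$.

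\subsection{The groups and their flows of weights}\label{sectGroups}\hspace*{\fill}

Fix data as in Definition \ref{defLinear}. Since the orbits in $J$ are finite, we can choose powers of two $q_j\geq2$, constant on orbits, such that
\begin{equation}\label{summable}
\sum_{j\in J}\tfrac{1}{q_j}<+\infty.
\end{equation}
The field $\KK_{q_j}$ has characteristic $2$, so the map $x\mapsto\ell_j(x)\varpi^{-1}$ from $X$ to $\KK_{q_j}$ is additive. Consequently
\[
V=\Bigl\{(x,\xi)\in X\times\prod_{j\in J}\KK_{q_j}\Bigm|\xi_j-\ell_j(x)\varpi^{-1}\in\cO_{q_j}\text{ for all but finitely many }j\Bigr\}
\]
is a group. The coordinates $x$ and $\eta_j=\xi_j-\ell_j(x)\varpi^{-1}$ identify it with $X\times\prod'_j(\KK_{q_j},\cO_{q_j})$, and we give it the corresponding locally compact topology.

Let $T=\bigoplus_{j}\Theta_{q_j}$, with $\Lambda$ permuting the summands. For $\tau\in T$ and $\lambda\in\Lambda$ put
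\[
\tau(x,\xi)=\bigl(x,(\tau_j\xi_j)_j\bigr),\qquad
\lambda(x,\xi)=\bigl(\lambda x,(\xi_{\lambda^{-1}j})_j\bigr).
\]
In the coordinates $(x,\eta)$ these transformations read, respectively,
\[
\eta'_j=\tau_j\eta_j+(\tau_j-1)\ell_j(x)\varpi^{-1}
\qquad\text{and}\qquad
\eta'_{\lambda j}=\eta_j+\bigl(\ell_j(x)-\ell_{\lambda j}(\lambda x)\bigr)\varpi^{-1}.
\]
In both formulas the second summand is identically zero for all but finitely many $j$. We thus obtain an action of $T\rtimes\Lambda$ on $V$ by continuous automorphisms, and Fubini's theorem gives
\[
\delta_V(\tau\lambda)=-\sum_{j\in J}v(\tau_j)\log q_j\in\Gamma.
\]

This homomorphism does not involve the numbers $a_j$. We will use $W$ to replace it by
\[
\kappa\colon T\rtimes\Lambda\ni\tau\lambda\longmapsto\sum_{j\in J}a_jv(\tau_j)\in\Gamma,
\]
which is a homomorphism because the $a_j$ are constant on orbits. Define
\begin{equation}\label{EQ}
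E=V\times W,\qquad
Q=\bigl\{(g,p)\in(T\rtimes\Lambda)\times P\bigm|\delta_V(g)+\delta_W(p)=\kappa(g)\bigr\}.
\end{equation}
Then $Q$ acts on $E$ and $\delta_E(g,p)=\kappa(g)$. Since $\delta_W(P)=\Gamma$, the projection $Q\to T\rtimes\Lambda$ is surjective. Its kernel is $P^0$.

\begin{theorem}\label{thmTwisted}
Let $G=\widehat{E}\rtimes Q$ with $E$ and $Q$ as in \eqref{EQ}. Then
\begin{enumerate}
\item\label{tw1} $G$ is totally disconnected and solvable, and if $\Lambda$ acts trivially on $J$ then $Q$ is abelian and $G$ is metabelian,
\item\label{tw2} the action of $Q$ on $E$ is free, and $L(G)$ is injective, properly infinite and has no direct summand of type $\mathrm{I}$,
\item\label{tw3} the flow of weights of $L(G)$ is the Mackey range of the cocycle \eqref{linear}.
\end{enumerate}
\end{theorem}

\begin{proof}
Ad \eqref{tw1}. The group $E$ has exponent $6$, and $T$, $\Lambda$ and $P$ are abelian. If $\Lambda$ acts trivially on $J$ then $T\rtimes\Lambda$ is a direct product.

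Ad \eqref{tw2}. Take a non-trivial element $(\tau\lambda,p)\in Q$. If $p$ is non-trivial, it moves almost every point of $W$. If $\lambda$ is non-trivial, it moves almost every point of $X$. In the remaining case $\tau_j\neq1$ for some $j$, and the fixed points lie in the null set $\{\xi_j=0\}$. So the action is free. The algebra $L(G)\cong\Linf(E)\rtimes Q$ is injective because $Q$ is amenable. The last two properties follow from Theorem \ref{thmRep} and Lemma \ref{lemType} applied to $Q_1=P^0$.

Ad \eqref{tw3}. We have to find the bounded functions on $V\times W\times\RR$ which are invariant under
\[
(y,w,s)\longmapsto\bigl(gy,pw,s-\kappa(g)\bigr),\qquad(g,p)\in Q.
\]
By Theorem \ref{thmRep}, invariance under $P^0$ means that the function does not depend on $w$. As $Q$ maps onto $T\rtimes\Lambda$, we are left with the functions on $V\times\RR$ invariant under
\begin{equation}\label{action1}
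(y,s)\longmapsto\bigl(gy,s-\kappa(g)\bigr),\qquad g\in T\rtimes\Lambda.
\end{equation}

By \eqref{summable} and Lemma \ref{lemProd}\eqref{lemProd1}, at almost every point of $V$ all but finitely many $\eta_j$ are units of $\cO_{q_j}$. When $\eta_j$ is a unit, the element $\xi_j=\ell_j(x)\varpi^{-1}+\eta_j$ has valuation $-[\ell_j(x)]$. Moreover, almost everywhere no $\xi_j$ vanishes. Hence
\[
\beta(x,\xi)=\sum_{j\in J}a_j\Bigl(v(\xi_j)+\bigl[\ell_j(x)\bigr]\Bigr)
\]
is almost everywhere a finite sum. For $\tau\in T$ and $\lambda\in\Lambda$ we have
\begin{align*}
\beta\bigl(\tau(x,\xi)\bigr)&=\beta(x,\xi)+\kappa(\tau),\\
\beta\bigl(\lambda(x,\xi)\bigr)&=\sum_{j\in J}a_{\lambda j}\Bigl(v(\xi_j)+\bigl[\ell_{\lambda j}(\lambda x)\bigr]\Bigr)=\beta(x,\xi)+c(\lambda,x).
\end{align*}
The substitution $s'=s+\beta(x,\xi)$ preserves the measure and commutes with translations of $\RR$. It turns \eqref{action1} into
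\[
\tau(x,\xi,s')=\bigl(\tau(x,\xi),s'\bigr),\qquad
\lambda(x,\xi,s')=\bigl(\lambda(x,\xi),s'+c(\lambda,x)\bigr).
\]

For fixed $x$ the action of $\Theta_{q_j}$ on the coordinate $\eta_j$ is conjugate, by a translation, to the action by multiplication, so it is ergodic.By Lemma \ref{lemProd}\eqref{lemProd2}, $T$ acts ergodically on every fiber of $V\to X$. The $T$-invariant functions are therefore exactly the functions of $(x,s')$. On these $\Lambda$ acts by the skew product associated with $c$, which proves \eqref{tw3}.
\end{proof}

\section{Mackey ranges of linear cocycles}\label{sectCocycles}

\subsection{Cocycles on the tail relation}\hspace*{\fill}

For a probability space $Z$ we equip $Z\times\FF_2^{\NN}$ with the product measure. Let $\cT_N$ be the equivalence relation on this space which identifies $(z,\eps)$ and $(z,\eps')$ whenever $\eps_n=\eps'_n$ for all $n>N$, and put $\cT=\bigcup_N\cT_N$. Suppose that $f_n$ ($n\in\NN$) are real measurable functions such that $f_n$ depends only on $(z,\eps_n,\eps_{n+1},\dotsc)$. Then
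\begin{equation}\label{tail}
c_f(\omega',\omega)=\sum_{n=1}^\infty\bigl(f_n(\omega')-f_n(\omega)\bigr),\qquad(\omega',\omega)\in\cT
\end{equation}
is a finite sum and defines a cocycle.

Ergodic flows are known to be Mackey ranges over the hyperfinite relation (\cite{GS,AEG}), and the normal form \eqref{tail} is classical (cf.~\cite{PS}). We need a version for non-ergodic flows, which can be derived quickly from Theorem \ref{thmRep}.

\begin{proposition}\label{propTail}
Let $F$ be a flow on $(Y,\nu)$ and let $Z$ be the space of its ergodic components. Then $F$ is the Mackey range of a cocycle of the form \eqref{tail}.
\end{proposition}

\begin{proof}
Let $P\times P$ act on $Y\times W\times W$ by
\[
(p,p')(y,w,w')=\bigl(F_{\delta_W(p)}y,pw,p'w'\bigr)
\]
and let $\Omega=Y\times W\times W\times\RR$ be the Maharam extension, with last coordinate $r$. The action on $\Omega$ is free and measure preserving. Consider the cocycle $c\bigl((p,p'),\omega\bigr)=-\delta_W(p)$.

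Let $\phi\in\Linf(\Omega\times\RR)$ be invariant under the skew product. By Theorem \ref{thmRep}, invariance under $P^0\times P^0$ shows that $\phi$ depends only on $(y,r,s)$. The second copy of $P$ fixes $y$ and $s$ and translates $r$ by the elements of the dense group $\Gamma$, so $\phi$ depends only on $(y,s)$. Invariance under the first copy of $P$ now says that $\phi(F_ty,s-t)=\phi(y,s)$ for all $t\in\Gamma$, and by continuity this holds for all $t\in\RR$. Hence the invariant functions are exactly those of the form $\phi_0(F_sy)$ with $\phi_0\in\Linf(Y)$. In other words, the Mackey range of $c$ is $F$. Looking at the functions which do not depend on $s$, we also find that $\Linf(\Omega)^{P\times P}=\Linf(Z)$.

The last equality shows that the set $\Omega_0=Y\times W_0\times W_0\times[0,1]$ meets almost every orbit. The orbit relation restricted to $\Omega_0$ preserves a finite measure, and it is hyperfinite by \cite{CFW}. Its classes are infinite, because $\Omega_0$ is invariant under the infinite group of elements all of whose entries have valuation zero. By Dye's theorem (\cite{Dye}), a hyperfinite relation with infinite classes preserving a finite measure is determined up to orbit equivalence by its algebra of invariant functions. We may therefore identify our relation with $\cT$ and regard $c$ as a cocycle on $\cT$ with Mackey range $F$.

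For $\omega=(z,\eps)$ let $\omega^{(n)}$ be obtained by replacing $\eps_1,\dotsc,\eps_n$ with zeros, and put $f_n(\omega)=c\bigl(\omega^{(n-1)},\omega^{(n)}\bigr)$. This function depends only on $(z,\eps_n,\eps_{n+1},\dotsc)$, and $c\bigl(\omega,\omega^{(N)}\bigr)=\sum_{n\leq N}f_n(\omega)$. It follows that $c=c_f$.
\end{proof}

\subsection{Linearization}\hspace*{\fill}

First we realize the space $Z$ by group automorphisms.

\begin{lemma}\label{lemCenter}
For any probability space $Z$ there exist a compact abelian group $C$ of exponent $2$ and a countably infinite direct sum $\Lambda_0$ of cyclic groups, acting on $C$ by automorphisms with finite orbits on $\widehat{C}$, such that $\Linf(C)^{\Lambda_0}\cong\Linf(Z)$. If $Z$ is a point or has no atoms, the action can be chosen trivial.
\end{lemma}

\begin{proof}
We first treat three cases.
\begin{itemize}
\item If $Z$ has no atoms, let $\ZZ$ act trivially on $\FF_2^{\NN}$.
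\item If $Z$ consists of $k$ atoms, take $C=\cO_2/\varpi^{k-1}\cO_2$ for finite $k$ and $C=\cO_2$ for $k=\infty$. Let $\Lambda_0$ be the free abelian group of elements of $\Theta_2$ with valuation zero, acting by multiplication. The invariant functions are the functions of the valuation.
\item If $\Linf(Z)\cong\CC\oplus\Linf([0,1])$, let $d\in\bigoplus_{\NN}\FF_2$ act on $\FF_2\times\FF_2^{\NN}$ by $(b,x)\mapsto(b,x+bd)$. This action is ergodic on $\{b=1\}$ and trivial on $\{b=0\}$.
\end{itemize}
Each of these actions preserves a basis of open subgroups of $C$, so the orbits on $\widehat{C}$ are finite. Every other algebra $\Linf(Z)$ is a tensor product of one from the second case and the one from the third case, and it is realized by the product of the two actions.
\end{proof}

\begin{theorem}\label{thmLinear}
Every flow $F$ is the Mackey range of a linear cocycle for which $\Lambda$ is a direct sum of cyclic groups. If $F$ is ergodic, or its space of ergodic components has no atoms, we can arrange that $\Lambda$ acts trivially on $J$.
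\end{theorem}

\begin{proof}
Take $Z$ and $(f_n)_{n\in\NN}$ from Proposition \ref{propTail}, and $C$ and $\Lambda_0$ from Lemma \ref{lemCenter}. Define
\[
X=X_0\times\prod_{n=1}^\infty\FF_2^{\ZZ},\qquad X_0=C\times\FF_2^{\Lambda_0},\qquad
\Lambda=\Lambda_0\oplus\bigoplus_{n=1}^\infty\ZZ.
\]
Here $\Lambda_0$ acts on $X_0$ by the product of the given action and the Bernoulli shift, while the $n$-th copy of $\ZZ$ shifts the coordinate $x_n\in\FF_2^{\ZZ}$. The action of $\Lambda$ is free. Since Bernoulli shifts of infinite groups are weakly mixing, we have $\Linf(X_0)^{\Lambda_0}=\Linf(C)^{\Lambda_0}$, and we identify this algebra with $\Linf(Z)$. Only the measure class on $Z$ is relevant, so we may use the image of the Haar measure.

Setting $\eps_n=x_n(0)$ we regard the $f_n$ as functions on $X$. Put
\[
c_1(\lambda,x)=\sum_{n=1}^\infty\bigl(f_n(\lambda x)-f_n(x)\bigr).
\]
We claim that the Mackey range of $c_1$ is $F$. Let $\Lambda_N\subset\Lambda$ be the sum of $\Lambda_0$ and the first $N$ copies of $\ZZ$. On $\Lambda_N$ the cocycle $c_1$ is the coboundary of $S_N=f_1+\dotsb+f_N$. Thus the functions invariant under the skew product action of $\Lambda_N$ are the functions of
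\[
\bigl(z,x_{N+1},x_{N+2},\dotsc,s-S_N(x)\bigr).
\]
Let us separate the digits $\eps_n$ from the remaining digits of $x_n$. Then these functions form the algebra $\cA_N\vtens\cB_N$, where
\begin{itemize}
\item $\cA_N\subset\Linf(Z\times\FF_2^{\NN}\times\RR)$ consists of the functions of $(z,\eps_{N+1},\eps_{N+2},\dotsc,s-S_N)$, which are precisely the functions invariant under the skew product of $\cT_N$ by $c_f$,
\item $\cB_N$ consists of the functions of the digits $x_n(k)$ with $n>N$ and $k\neq0$.
\end{itemize}
By Kolmogorov's zero-one law $\bigcap_N\cB_N=\CC$, and so
\[
\bigcap_N\bigl(\cA_N\vtens\cB_N\bigr)=\Bigl(\bigcap_N\cA_N\Bigr)\vtens\Bigl(\bigcap_N\cB_N\Bigr)=\bigcap_N\cA_N.
\]
Hence $c_1$ and $c_f$ have the same Mackey range, as claimed.

Next we replace $c_1$ by a cohomologous linear cocycle. The function $f_n$ factors through the compact group $C\times\prod_{m\geq n}\FF_2$ and is $\Lambda_0$-invariant. The continuous $\FF_2$-valued homomorphisms on this group form an increasing union of finite $\Lambda_0$-invariant subgroups. Truncate $f_n$ and take its conditional expectation with respect to the $\sigma$-algebra generated by one such subgroup $L_n$. The result is as close to $f_n$ in measure as we wish, and it is a real linear combination of the characters
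\[
(-1)^{\ell(x)}=1-2\bigl[\ell(x)\bigr],\qquad\ell\in L_n,
\]
with coefficients constant on $\Lambda_0$-orbits. Since $\Gamma$ is dense in $\RR$, a small change of the coefficients gives a function
\[
g_n(x)=b_n+\sum_{\ell\in L_n}a_{n,\ell}\bigl[\ell(x)\bigr],\qquad b_n\in\RR,\ a_{n,\ell}\in\Gamma,
\]
with $a_{n,\ell}$ still constant on orbits, such that $|f_n-g_n|\leq2^{-n}$ outside a set of measure at most $2^{-n}$. By the Borel--Cantelli lemma the series $h=\sum_n(f_n-g_n)$ converges almost everywhere. For $\lambda\in\Lambda_N$ and $n>N$ we have $g_n\circ\lambda=g_n$, so
\[
c(\lambda,x)=\sum_{n=1}^\infty\bigl(g_n(\lambda x)-g_n(x)\bigr)=c_1(\lambda,x)-h(\lambda x)+h(x)
\]
is a well defined cocycle with Mackey range $F$.

It remains to see that $c$ is linear. Let $J=\{(n,\ell)\mid n\in\NN,\ \ell\in L_n\}$, and let $\ell_{(n,\ell)}$ be $\ell$ viewed as a homomorphism on $X$. Define $\lambda(n,\ell)=(n,\ell\circ\lambda_0^{-1})$, where $\lambda_0$ is the component of $\lambda$ in $\Lambda_0$. For $\lambda\in\Lambda_N$ we have $\ell_{\lambda j}\circ\lambda=\ell_j$ whenever $j=(n,\ell)$ with $n>N$. The conditions of Definition \ref{defLinear} are thus satisfied, and reindexing the sum which defines $g_n(\lambda x)$ shows that $c$ is given by \eqref{linear}. If $\Lambda_0$ acts trivially on $C$ then $\Lambda$ acts trivially on $J$.
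\end{proof}

\section{Injective factors as \texorpdfstring{$L(G)$}{L(G)}}\label{sectFactors}

\begin{theorem}\label{thmCont}
Let $\rM$ be a properly infinite injective von Neumann algebra without direct summands of type $\mathrm{I}$. Then $\rM\cong L(G)$ for a totally disconnected solvable locally compact group $G$. If the center of $\rM$ is trivial or has no minimal projections, $G$ can be chosen metabelian.
\end{theorem}

\begin{proof}
By Theorem \ref{thmLinear} the flow of weights of $\rM$ is the Mackey range of a linear cocycle. Let $G$ be the group attached to this cocycle in Theorem \ref{thmTwisted}. Then $\rM$ and $L(G)$ satisfy the hypotheses of Theorem \ref{thmClass}, so they are isomorphic.
\end{proof}

\begin{theorem}\label{thmFactors}
For an injective factor $\rM$ with separable predual the following are equivalent:
\begin{enumerate}
\item\label{f1} $\rM\cong L(G)$ for a totally disconnected metabelian locally compact group $G$,
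\item\label{f2} $\rM\cong\Linf(\GG)$ for a locally compact quantum group $\GG$,
\item\label{f3} $\rM$ is not isomorphic to $M_n(\CC)$ for any $n$ with $1<n<\infty$.
\end{enumerate}
\end{theorem}

\begin{proof}
To pass from \eqref{f1} to \eqref{f2} take for $\GG$ the dual of $G$. If $\Linf(\GG)$ is finite-dimensional then it has a character, namely the counit, so \eqref{f2} implies \eqref{f3}.

Assume \eqref{f3}. Types $\mathrm{II}_\infty$ and $\mathrm{III}$ are covered by Theorem \ref{thmCont}, and the other cases are classical. The trivial group gives $\CC$, and the lamplighter group $(\ZZ/2\ZZ)\wr\ZZ$ gives the injective factor of type $\mathrm{II}_1$. The algebra of the affine group $\KK_2\rtimes\KK_2^\times$ is $\Linf(\KK_2^\times)\rtimes\KK_2^\times$, the factor of type $\mathrm{I}_\infty$.
\end{proof}

In particular, there are injective group factors which are not infinite tensor products of type $\mathrm{I}$ factors: it suffices to take a flow which is not approximately transitive (\cite{CW1}). The construction also has a purely ergodic-theoretic consequence.

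\begin{corollary}
Every ergodic non-singular transformation of type $\mathrm{III}$ is orbit equivalent to a free action of a countable abelian group by continuous automorphisms of a locally compact abelian group equipped with its Haar measure.
\end{corollary}

\begin{proof}
Apply the proof of Theorem \ref{thmCont} to the factor associated with the transformation. It yields a free action of an abelian group $Q$ on $E$ with isomorphic crossed product. The orbit relation of $Q$ is hyperfinite (\cite{CFW}), and ergodic hyperfinite relations with isomorphic factors are orbit equivalent (\cite{Krieger}).
\end{proof}

\section{Direct summands of type \texorpdfstring{$\mathrm{I}$}{I}}\label{sectTypeI}

Up to isomorphism, $\Linf([0,1])\vtens\B(\ell^2)$ is the only properly infinite von Neumann algebra of type $\mathrm{I}$ without minimal projections. In this section we attach it as a direct summand to the algebras of Theorem \ref{thmCont}, and so obtain the following result.

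\begin{theorem}\label{thmDiffuse}
Let $\rM$ be a properly infinite von Neumann algebra with separable predual and without minimal projections. Then $\rM$ is injective if and only if $\rM\cong L(G)$ for a totally disconnected solvable locally compact group $G$.
\end{theorem}

The proof uses one more action of the group $Q$. By a \emph{fundamental domain} we mean a Borel set whose translates by distinct group elements are disjoint and together cover a conull set.

\begin{lemma}\label{lemDomain}
Let $Q$ be as in \eqref{EQ} and assume that $\Lambda$ is a direct sum of cyclic groups. Then $Q$ acts with a fundamental domain, by measure preserving automorphisms, on a locally compact abelian group $E'$ of exponent $2$ which is neither compact nor discrete.
\end{lemma}

\begin{proof}
Let first $A=\bigoplus_iA_i$ be a countable direct sum of cyclic groups. Choose powers of two $r_i\geq2$ with $\sum_i\frac{1}{r_i}<+\infty$.
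\begin{itemize}
\item If $A_i=\ZZ$, let it act on $E_i=\KK_{r_i}$ by the powers of $\varpi$, and put $U_i=\cO_{r_i}$ and $\Phi_i=\cO_{r_i}^\times$.
\item If $A_i$ is finite, let it permute the coordinates of $E_i=\KK_{r_i}^{A_i}$, and put $U_i=\cO_{r_i}\times(\varpi\cO_{r_i})^{A_i\setminus\{0\}}$. The action is free and the translates of $\cO_{r_i}^\times\times(\varpi\cO_{r_i})^{A_i\setminus\{0\}}$ are disjoint, so this set can be enlarged to a fundamental domain $\Phi_i$.
\end{itemize}
In both cases $\Phi_i$ is a fundamental domain for $A_i$ and $m_i(U_i\setminus\Phi_i)\leq\frac{1}{r_i}$. By Lemma \ref{lemProd}\eqref{lemProd1}, the points of $E_A=\prod'_i(E_i,U_i)$ whose $i$-th coordinate lies in $\Phi_i$ for every $i$ form a fundamental domain $\Phi_A$ for $A$.

By unique factorization each $\Theta_q$ is a direct sum of cyclic groups, so the construction applies to $T$, $\Lambda$ and $P$. The group $\Lambda$ permutes the cyclic summands of $T$ with finite orbits. Choosing the $r_i$ constant on these orbits, we extend the action of $T$ on $E_T$ to $T\rtimes\Lambda$. Then $(T\rtimes\Lambda)\times P$ acts on $E''=E_T\times E_\Lambda\times E_P$, where the action on $E_\Lambda$ goes through the quotient $\Lambda$. The set $\Phi_T\times\Phi_\Lambda\times\Phi_P$ is a fundamental domain, since almost every point is moved into it by a unique choice of $p\in P$ and $\lambda\in\Lambda$, followed by a unique $\tau\in T$. A union of translates of this set is a fundamental domain for the subgroup $Q$.

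Finally put $E'=E''\times\widehat{E''}$. The action of $Q$ on $E'$ preserves the measure and still has a fundamental domain. Since $E'$ has a local field as a direct factor, it is neither compact nor discrete.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmDiffuse}]
Solvable groups are amenable, so their von Neumann algebras are injective. Conversely, let $\rM$ be injective. If it has no summand of type $\mathrm{I}$, we apply Theorem \ref{thmCont}. If it is of type $\mathrm{I}$, we take $G=\ZZ\times(\KK_2\rtimes\KK_2^\times)$. In the remaining case
\[
\rM\cong\rM_1\oplus\bigl(\Linf([0,1])\vtens\B(\ell^2)\bigr)
\]
with $\rM_1$ as in Theorem \ref{thmCont}. Write $\rM_1\cong\Linf(E)\rtimes Q$ as in the proof of that theorem and take $E'$ from Lemma \ref{lemDomain}, with fundamental domain $\Phi$.

Let $D\subset E'$ be a countable dense $Q$-invariant subgroup, equipped with the discrete topology. The solvable group $\widetilde{Q}=D\rtimes Q$ acts by automorphisms on $\widetilde{E}=\FF_2\times E\times E'$ according to
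\[
d(b,e,e')=(b,e,e'+bd),\qquad g(b,e,e')=(b,ge,ge'),\qquad d\in D,\ g\in Q.
\]
Let $G$ be the semidirect product of the dual of $\widetilde{E}$ by $\widetilde{Q}$. It is totally disconnected and solvable. The algebra $L(G)\cong\Linf(\widetilde{E})\rtimes\widetilde{Q}$ splits into two summands corresponding to the values of $b$.

On $\{b=0\}$ the group $D$ acts trivially, so this summand is $\Linf(E\times E'\times\widehat{D})\rtimes Q$. The set $E\times\Phi\times\widehat{D}$ is a non-atomic fundamental domain and $Q$ is infinite. Hence the summand is isomorphic to $\Linf([0,1])\vtens\B(\ell^2)$.

On $\{b=1\}$ the action is free, because $Q$ acts freely on $E$ and $D$ acts freely on $E'$. The action of $D$ on $E'$ is ergodic and measure preserving, and $\delta_{E'}=0$ on $Q$. Therefore an invariant function on the Maharam extension does not depend on $e'$, and the flow of weights of this summand is that of $\Linf(E)\rtimes Q$. The summand is injective, and Lemma \ref{lemType} applies to it with $Q_1=D$. By Theorem \ref{thmClass} it is isomorphic to $\rM_1$.
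\end{proof}

The construction leaves the following points open.

\begin{questions}
\noindent
\begin{enumerate}
\item Can the assumption on minimal projections be removed from Theorem \ref{thmDiffuse}? A test case is the direct sum of $\B(\ell^2)$ and the injective factor of type $\mathrm{III}_1$.
\item The groups of Section \ref{sectTwisted} are not compactly generated. Which injective factors of type $\mathrm{III}_0$ are von Neumann algebras of compactly generated groups?
\end{enumerate}
\end{questions}

\end{document}
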